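\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bP}{{\mathbb P}}
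\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\title{Kodaira--Saito vanishing for dg categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove vanishing theorems of Kodaira type for the Hochschild homology of a smooth and proper complex dg category that is linear over a smooth projective variety. The fibres may be singular, and the category need not come from geometry. The results are: a) the Kodaira--Saito vanishing theorem for the associated Higgs complex; b) Koll\'ar's vanishing theorem and, over a curve, Fujita's semipositivity theorem for the top Hochschild homology sheaf; c) the generic vanishing theorem over an abelian variety. They extend theorems of Saito, Koll\'ar, Fujita, Hacon and Popa--Schnell from morphisms of varieties to dg categories. The proof goes through positive characteristic and uses no polarization.
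\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two of the main algebraic consequences of Hodge theory are degeneration theorems and vanishing theorems. For smooth and proper dg categories, degeneration was proved by Kaledin \cite{Kal}. This paper is about vanishing.

The model is the following theorem of Saito \cite[Proposition 2.33]{Sa2}. For a Higgs sheaf $(\sE,\theta)$ on a smooth variety $S$ of dimension $d$, we write
$$
\Omega^*(\sE)=\bigl[\sE\xrightarrow{\ \theta\ }\Omega^1_S\otimes\sE\xrightarrow{\ \theta\ }\cdots\xrightarrow{\ \theta\ }\Omega^d_S\otimes\sE\bigr]
$$
for its Higgs complex, placed in degrees $0,\dots,d$.

\begin{theorem}[Saito]\label{saito}
Let $f:X\to S$ be a morphism of smooth complex projective varieties, and let $\sE=\bigoplus_j\mathrm{Gr}^F\sH^jf_+\sO_X$ be the graded Higgs sheaf of its Gau{\ss}--Manin $D$-modules. For every ample line bundle $L$ on $S$,
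$$
\bH^i(S,\Omega^*(\sE)\otimes L)=0\quad(i>d),\qquad
\bH^i(S,\Omega^*(\sE)\otimes L^{-1})=0\quad(i<d).
$$
\end{theorem}

For $X=S$ this is the Kodaira--Akizuki--Nakano theorem. In general it contains Koll\'ar's vanishing theorem for the sheaves $R^jf_*\omega_X$ \cite{Ko}.

The sheaf $\sE$ can be recovered from the category $\Perf(X)$ and the action of $\Perf(S)$ on it. Indeed, let $\sC$ be any smooth and proper dg category over $\C$ which is \emph{$S$-linear}, that is, a module over $\Perf(S)$. Its Hochschild homology is the hypercohomology of a complex of sheaves $N$ on $S$, and differential forms on $S$ act on $N$. Koszul duality turns this action into a graded Higgs sheaf $\sE_{\sC}$ (\S2). Where $\sC$ is smooth over $S$, this sheaf is the relative Hochschild homology with its Kodaira--Spencer field. One can therefore ask whether Theorem \ref{saito} holds for $\sC$.

The question belongs to the programme of extending Hodge theory to dg categories \cite{KKP}. The known relative results mostly concern categories that are smooth over the base. For these, Getzler \cite{Ge} constructed the Gau{\ss}--Manin connection, Mathew \cite{Ma} gave a proof of relative degeneration, and Petrov--Vaintrob--Vologodsky \cite{PVV} proved the local monodromy theorem. Iwanari \cite{Iw} constructed $D$-modules from general $S$-linear categories, and Pomerleano--Seidel \cite{PoSe} studied smooth algebras over the affine line through a Fourier--Laplace transform. We know of no vanishing theorem in this setting. The proofs of Theorem \ref{saito} rest on polarizable Hodge modules, and those of Koll\'ar's theorem use Hodge theory on varieties lying over $X$. A dg category comes with neither. Our main result is that the theorem still holds.

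\begin{theoremA}[Theorem \ref{main}]
Let $S$ be a smooth complex projective variety of dimension $d$, and let $\sC$ be an $S$-linear dg category which is smooth and proper over $\C$. For every ample line bundle $L$ on $S$,
$$
\bH^i(S,\Omega^*(\sE_{\sC})\otimes L)=0\quad(i>d),\qquad
\bH^i(S,\Omega^*(\sE_{\sC})\otimes L^{-1})=0\quad(i<d).
$$
\end{theoremA}

The second result involves only Hochschild homology. Let $\sK_{\sC}=\sH^{-n}(N)$, where $n$ is the largest integer for which this sheaf is nonzero; put $\sK_{\sC}=0$ if $N=0$. For $\sC=\Perf(X)$ one has $\sK_{\sC}=f_*\omega_X$ whenever the latter is nonzero.

\begin{theoremB}[Corollaries \ref{kollar} and \ref{fujita}]
In the situation of Theorem A,
$$
H^i(S,\sK_{\sC}\otimes L)=0,\quad i>0.
$$
If $L$ is also globally generated, then so is $\sK_{\sC}\otimes L^{d+1}$. If $S$ is a curve, every locally free quotient of $\sK_{\sC}\otimes\omega_S^{-1}$ has nonnegative degree.
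\end{theoremB}

The third result extends generic vanishing theorems of Green--Lazarsfeld \cite{GL}, Hacon \cite{Ha} and Popa--Schnell \cite{PS}.

\begin{theoremC}[Corollary \ref{gv}]
In the situation of Theorem A, suppose that $S$ is an abelian variety. Let $\sF$ be $\sK_{\sC}$ or any graded piece of $\sE_{\sC}$. Then
$$
\operatorname{codim}\{P\in\mathrm{Pic}^0(S):H^i(S,\sF\otimes P)\neq0\}\geq i\quad\text{for all }i.
$$
In particular $\chi(S,\sF)\geq0$.
\end{theoremC}

The proof of Theorem A has two parts. The first is local. We need to know that $\sE_{\sC}$ is Cohen--Macaulay with Lagrangian support in $T^*S$, and that it is the associated graded of a filtered $D$-module (Theorem \ref{strict}). For morphisms of varieties this is due to Saito \cite{Sa1}. Lacking a published proof for dg categories, we give one. It rests on a degeneration statement of Barannikov--Kontsevich type, whose commutative form was proved by reduction modulo $p$ in \cite[\S4.7]{OV}. We follow the version of the Deligne--Illusie method \cite{DI} due to Kaledin and Mathew, in which one has to show that topological Hochschild homology has no torsion for the B\"okstedt class. Mathew's argument for this uses a bound on degrees, which is lost after twisting. We compare with characteristic zero instead, much as Faltings \cite{Fa} deduces degeneration from the Hodge--Tate decomposition.

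The second part is global. It uses branched covers, as in Esnault--Viehweg \cite{EV} and Schnell \cite{Sc}, and twisting by one-forms, as in \cite{GL}. The new difficulty is that degeneration on the covers controls a complex with cohomology $\sE_{\sC}$, and not $\sE_{\sC}$ itself. For varieties one passes from one to the other by the decomposition theorem. Here we use hyperplane sections to confine the relevant spectral sequence to three columns, and an Euler characteristic count to kill the outer two (Proposition \ref{three}).

\begin{remark*}
We prove nothing about weights. In particular we claim neither the decomposition theorem nor Koll\'ar's torsion-freeness theorem for dg categories.
\end{remark*}

Section 2 constructs $\sE_{\sC}$. Section 3 contains the local part of the proof and Section 4 the global part. Theorems B and C are deduced in Section 5. The Appendix provides the integral models used in Section 3.

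\section{Higgs complexes of dg categories}

Categories are pretriangulated and idempotent complete, and operations on complexes and algebras are derived. Complexes are graded cohomologically, with $\pi_i=H^{-i}$. An algebra over a commutative ring is \emph{smooth} if it is perfect as a bimodule. In this section and the next, $S$ is a smooth complex variety of dimension $d$, not necessarily projective.

\subsection{The construction}

\begin{definition}
A \emph{family} over $S$ is an associative algebra $\sA$ in $\Perf(S)$ such that $\sA(U)=R\Gamma(U,\sA)$ is smooth over $\C$ for every affine open $U\subset S$.
\end{definition}

Smoothness is required over $\C$, not over $S$. The condition says that the diagonal is a compact $\sA\boxtimes\sA^{op}$-module on $S\times S$, so it can be checked on an affine cover.

\begin{lemma}\label{family}
Let $S$ and $\sC$ be as in Theorem A. Then $\sC$ is the category of perfect modules over a family.
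\end{lemma}

\begin{proof}
Let $G$ be a generator of $\sC$ and let $\sA$ be its endomorphism algebra relative to $S$. Then $\sC$ is the category of perfect $\sA$-modules. As $\sC$ is proper, $R\Gamma(S,\sA\otimes P)$ is finite dimensional for all $P\in\Perf(S)$. As $\Perf(S)$ is smooth, this implies that $\sA$ is perfect. Restriction to an affine open $U$ is a localization, so $\End(G)\to\sA(U)$ is a homological epimorphism. The diagonal bimodule of $\sA(U)$ is therefore induced from that of $\End(G)$, and is perfect.
\end{proof}

Fix a family $\sA$. Let $N$ be the complex of sheaves $U\mapsto\HH(\sA(U)/\C)$. By smoothness, $N(U)$ lies in the thick subcategory of $\sO(U)$-modules generated by $\sA(U)$. Hence $N$ has bounded coherent cohomology.

Put $\Omega_S=\bigoplus_i\Omega^i_S[i]$. The multiplicative Hochschild--Kostant--Rosenberg theorem \cite{TVe,BN} identifies $\HH(\sO_S)$, functorially and as a commutative algebra with circle action, with $\Omega_S$ and its de Rham differential. So $N$ is represented by a sheaf of dg $\Omega_S$-modules $(N,b)$ with an operator $B$ of degree $-1$ such that
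$$
B^2=bB+Bb=0,\qquad [B,\eta]=d\eta\quad(\eta\in\Omega_S).
$$
Canonical truncations preserve this structure, and we always choose bounded representatives.

Let $\sR_S$ be the Rees algebra of the sheaf of differential operators. In \'etale coordinates it is generated by $\sO_S$, a central variable $t$, and $\xi_i=t\,\partial/\partial x_i$. We give $t$ and the $\xi_i$ degree $2$. Define a right dg $\sR_S$-module by
\begin{equation}\label{Mr}
M^r=N\otimes_{\sO_S}\sR_S,\qquad
\delta(n\otimes P)=bn\otimes P+Bn\otimes tP+\sum_i dx_i\cdot n\otimes\xi_iP,
\end{equation}
and let $M=M^r\otimes\omega_S^{-1}[-d]$ be the corresponding left module. Its de Rham complex $\DR(M)=\Omega_S\otimes M$ is a dg module over $(\Omega_S[t],td)$. This is the usual Koszul duality between $\Omega$-modules and $D$-modules \cite{Kap,BN}. By exactness of the Spencer resolution, the unit of adjunction
\begin{equation}\label{koszul}
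(N[t],b+tB)\longrightarrow\DR(M)
\end{equation}
is a quasi-isomorphism of dg $\Omega_S[t]$-modules.

\begin{definition}
The \emph{Higgs sheaf} of $\sA$ is $\sE=\bigoplus_q\sE^q$, where $\sE^q=\sH^q(M/t)$, with its action of $\sR_S/t=\Sym T_S$. Its support in $T^*S$ is denoted by $\Lambda$.
\end{definition}

Filtering $N$ by its truncations shows that $\sE$ is coherent on $T^*S$. The set $\Lambda$ is conic. The Higgs complex $\Omega^*(\sE)$ is the direct sum of the complexes of coherent sheaves
$$
\Omega^*_q(\sE)=\bigl[\sE^q\to\Omega^1_S\otimes\sE^{q+2}\to\cdots\to\Omega^d_S\otimes\sE^{q+2d}\bigr],
$$
each placed in degrees $0,\dots,d$. By Morita invariance, all of this depends only on the $S$-linear category of perfect $\sA$-modules. With Lemma \ref{family}, this defines $\sE_{\sC}$.

\begin{remark}
For $\sC=\Perf(X)$ one has $N=Rf_*\Omega_X$, and $M$ is the Rees module of the filtered direct image $f_+\sO_X$. Up to regrading, $\sE_{\sC}$ is then the sheaf in Theorem \ref{saito}.
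\end{remark}

\subsection{Base change and direct image}

\begin{lemma}\label{functorial}
Let $a:\sY\to S$ be smooth.
\begin{itemize}
\item[(i)] $a^*\sA$ is a family over $\sY$, with Hochschild complex $N_{\sY}=\Omega_{\sY}\otimes_{\Omega_S}N$.
\item[(ii)] Let $g:\sY\to T$ be smooth and projective, with $T$ smooth and affine. There is a family over $T$ whose module $M_T$ is quasi-isomorphic, over $\sO_T[t]$, to $Rg_*\DR_{\sY/T}(a^*M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $R\to R'$ be an affine chart of $a$, let $A$ be the algebra over $R$, and put $A'=A\otimes_RR'$. The $A'$-bimodule induced from $A$ is $A\otimes_R(R'\otimes_RR')$, so this bimodule is perfect. Since $R'$ is perfect over $R'\otimes_RR'$, the bimodule $A'$ is perfect too. The formula for $N_{\sY}$ holds because $\HH$ preserves relative tensor products.

(ii) Let $P$ be a generator of $\Perf(\sY)$. The algebra $R\Gamma(\sY,a^*\sA\otimes\mathcal End\,P)$ is perfect over $T$, and its modules are the $a^*\sA$-modules on $\sY$. Its diagonal bimodule is compact by (i). So it is a family over $T$. By Morita invariance and Mayer--Vietoris its Hochschild complex is $Rg_*N_{\sY}$. Now $\Omega_{\sY}$ is flat over $\Omega_S$, so \eqref{koszul} gives $N_{\sY}[t]\simeq\DR(a^*M)$. Thus
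$$
M^r_T\simeq Rg_*\bigl(\DR(a^*M)\otimes_{\sO_T[t]}\sR_T\bigr).
$$
This is the standard formula for the direct image of $a^*M$. As $g$ is smooth, the corresponding left module is computed by the relative de Rham complex.
\end{proof}

\section{$E_1$-degeneration theorem}

This section proves the following statement.

\begin{theorem}\label{strict}
Let $\sA$ be a family over $S$.
\begin{itemize}
\item[(i)] The Liouville form of $T^*S$ vanishes on the smooth locus of $\Lambda$.
\item[(ii)] $\sE$ is Cohen--Macaulay of dimension $d$ at every closed point of $\Lambda$.
\item[(iii)] The $t$-adic spectral sequence of $M$ degenerates at $E_1$. Equivalently, $\sH^*(M)$ has no $t$-torsion and $\sH^*(M)/t=\sE$.
\end{itemize}
\end{theorem}

\subsection{Twisted complexes}

We first derive Theorem \ref{strict} from a statement about a single unit.

\begin{proposition}\label{twisted}
Let $R=\C[x_1^{\pm1},\dots,x_r^{\pm1}]$ and $f=x_1$. Let $A$ be a family over $\Spec R$, with Hochschild complex $N$. Consider the finitely generated $\Z/2$-graded $R$-module $V=H(N,b+d\log f)$.
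\begin{itemize}
\item[(i)] The function $f$ is constant on every irreducible component of $\Supp V$.
\item[(ii)] If $\dim_{\C}V<\infty$, the $t$-adic spectral sequence of $(N[[t]],b+tB+d\log f)$ degenerates at $E_1$.
\end{itemize}
\end{proposition}

The proposition applies to any unit $f$ on a smooth affine variety $U$ whose ring of functions is generated by units: embed $U$ in a torus, with $f$ as first coordinate. Every point of a smooth variety has arbitrarily small neighbourhoods of this kind.

\begin{proof}[Proof of Theorem \ref{strict}, assuming Proposition \ref{twisted}]
Let $U\to S$ be \'etale, with $U$ affine and equipped with \'etale coordinates $x_1,\dots,x_d$. Write $N$ for the Hochschild complex over $U$, and let $f$ be a unit on $U$. The elements $c_i=\xi_i-\partial\log f/\partial x_i$ of $\sR_U$ commute with each other. In terms of them, \eqref{Mr} becomes the $\Z/2$-graded complex
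\begin{equation}\label{cform}
M^r(U)=\Bigl(N[c_1,\dots,c_d,t],\ \delta=b+tB+d\log f+\sum_ic_i\,dx_i\Bigr).
\end{equation}
The ideal $(c)$ defines the graph of $d\log f$ in $T^*U$. By Nakayama's lemma, the support of $V=H(N,b+d\log f)$ is
$$
Z_f=\{u\in U:d\log f(u)\in\Lambda\}.
$$

\emph{Step 1: the support.} Suppose that (i) fails. Then $\Lambda$ contains a smooth locally closed curve $\gamma$ on which the Liouville form is nowhere zero. The map $\gamma\to S$ is unramified. After shrinking $\gamma$, it factors as a closed immersion $\gamma\subset U$ followed by an \'etale map. The inclusion $\gamma\subset\Lambda$ gives a section $\eta$ of $\Omega^1_U|_\gamma$ whose image generates $\Omega^1_\gamma$. Shrink further and choose a function $f_0$ on $U$ whose differential generates $\Omega^1_\gamma$. For some unit $v$ on $\gamma$, the section $df_0-v\eta$ is conormal to $\gamma$. Subtracting from $f_0$ a suitable function vanishing on $\gamma$, we get $f$ with $df=v\eta$ along $\gamma$. After adding a constant and shrinking, $f$ is a unit. Since $\Lambda$ is conic, $\gamma\subset Z_f$. But $f$ is not constant on $\gamma$, contradicting Proposition \ref{twisted}(i). This proves (i), and hence $\dim\Lambda\leq d$.

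\emph{Step 2: a test function.} Let $z=(s,\eta)$ be a closed point of $\Lambda$. Embed a neighbourhood of $s$ in an affine space, and let $f$ be a general cubic polynomial with $f(s)=1$ and $df(s)=\eta$. At any other point these polynomials realize all $1$-jets. Since $\Lambda$ has codimension at least $d$, a dimension count shows that $Z_f$ is finite. Choose a small affine neighbourhood $U$ of $s$ on which $f$ is a unit, $Z_f=\{s\}$, and Proposition \ref{twisted} applies.

\emph{Step 3: deformation of the test function.} Let $K=(N[[c,t]],\delta)$ be the completion of \eqref{cform}. By the homological perturbation lemma, $K$ is homotopy equivalent over $\C[[c,t]]$ to a finite free complex $(V[[c,t]],\delta')$. We claim that $\delta'=0$.

Since $[B,x_i]=dx_i$, the operators $t\,\partial/\partial c_i+x_i$ commute with $\delta$. They define a connection on the finitely generated $\C[[c,t]][1/t]$-module $H(K)[1/t]$. Its Fitting ideals are therefore stable under all $\partial/\partial c_i$. A nonzero stable ideal is the unit ideal: its intersection with $\C[[c,t]]$ has a nonzero stable image in $\C[[c]]$, so it contains a unit. Thus $H(K)[1/t]$ is projective. As $c$ is a regular sequence, its rank equals the dimension of $H(K/c)[1/t]$ over $\C((t))$. By Proposition \ref{twisted}(ii) this is $\dim V$. Hence $\delta'=0$.

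Now $H(K/t)$ is the $c$-adic completion of $\sE(U)$, which is the completed stalk $\widehat{\sE}_z$ because $Z_f=\{s\}$. By the claim it is finite and free over $\C[[c]]$. This gives (ii). The claim also shows that the $t$-adic spectral sequence of $K$ degenerates. For an affine open $U_0\subset S$, the module $\sE(U_0)$ embeds in the product of the $\widehat{\sE}_z$ over the closed points $z$ of $\Lambda$ above $U_0$. Each component of this embedding is induced by a map of filtered complexes $M^r(U_0)\to K$. So the spectral sequence of $M^r(U_0)$ degenerates too. It converges because $M$ is bounded below and $t$ has degree $2$. This gives (iii).
\end{proof}

\subsection{Cartier isomorphism}\label{setup}

Keep the notation of Proposition \ref{twisted}. By Proposition \ref{spread}, there is a subring $\fo\subset\C$, smooth over $\Z$, and a model $A_{\fo}$ of $A$ which is perfect over $R_{\fo}=\fo[\Z^r]$ and smooth over $\fo$. Subscripts denote base change, and $N_{\fo}=\HH(A_{\fo}/\fo)$.

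An $R_{\fo}$-linear structure on an $\fo$-linear category is the same as an action of the torus $\T=B\Z^r$. Let $\Gamma\subset\T$ be the circle corresponding to $f$. It acts $R_{\fo}$-linearly on $\Perf(A_{\fo})$. Hence it acts on $\THH$ and on $\HH$, compatibly with the usual circle $S^1$ and with the cyclotomic Frobenius. These are modules over $\THH(\bS[f^{\pm1}])=\bS[L\Gamma]$, where $L\Gamma$ is the free loop group, and $\Gamma$ acts through the constant loops. Let $\beta\in H^2(B\Gamma)$ and $t\in H^2(BS^1)$ be generators, and put
$$
Q=\pi_*N^{h\Gamma},\qquad H=\pi_*N^{h(\Gamma\times S^1)}.
$$
The $t$-adic filtration gives a spectral sequence $Q[t]\Rightarrow H$.

Over $\C$, the commutative algebra of chains on $\Gamma$ is free on one class of degree $-1$. Its $S^1$-equivariant map to $\HH(\C[f^{\pm1}])$ is therefore determined by an element of $\pi_1\HH(\C[f^{\pm1}])^{hS^1}=\Omega^1_{\C[f^{\pm1}]}$. For a suitable orientation of $\Gamma$ this element is $d\log f$. Consequently
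$$
N_{\C}^{h(\Gamma\times S^1)}\simeq(N[\beta,t],\ b+tB+\beta\,d\log f).
$$
So $V=Q/(\beta-1)$, and we use this formula to define $V$ over any base. Proposition \ref{twisted}(ii) says that $Q_{\C}[t]\Rightarrow H_{\C}$ degenerates after inverting $\beta$.

The module $Q_{\fo}$ is finitely generated over $R_{\fo}[\beta]$. After localizing $\fo$, we may assume that it is free over $\fo$. As $N_{\fo}$ is bounded and $\fo$ is regular, the formation of $Q$ then commutes with base change. Fix a closed point of $\Spec\fo$, with residue field $k$ of odd characteristic $p$. Recall that $\pi_*\THH(k)=k[\sigma]$ with $\sigma\in\pi_2$. The Frobenius $\varphi:\THH(k)\to\THH(k)^{tC_p}\to k^{tC_p}$ is the $p$-th power map on $k$ and sends $\sigma$ to a unit \cite[\S IV.4]{NS}.

\begin{lemma}\label{cartier}
The cyclotomic Frobenius induces a $\Gamma$-equivariant equivalence
$$
\THH(A_k)\otimes_{\THH(k),\varphi}k^{tC_p}\simeq N_k^{tC_p}.
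$$
Moreover $\THH(A_k)$ is homologically bounded below.
\end{lemma}

For proper algebras this follows from \cite[\S2]{Ma}. We only know that $A_k$ is smooth and bounded, so we use the Frobenius with coefficients, as in \cite{KMN}.

\begin{proof}
The map is natural in the category $\Perf(A_k)$, hence equivariant. Let $J$ be a $k$-linear $A_k$-bimodule. Applying the Tate diagonal to each term of the cyclic bar construction, as in \cite[\S III.2]{NS}, gives a natural map
$$
\THH(A_k;J)\otimes_{\THH(k),\varphi}k^{tC_p}\longrightarrow
\HH(A_k/k;J\otimes_{A_k}\cdots\otimes_{A_k}J)^{tC_p},
$$
with $p$ factors on the right. For $J=A_k$ it is the map of the lemma. Both sides are exact in $J$, since the cross terms on the right have induced $C_p$-action. By smoothness, it suffices to treat $J=A_k\otimes_kA_k$. Then $\THH(A_k;J)=\THH(k)\otimes_kA_k$, which gives the last assertion. The map becomes the linearized Tate diagonal
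$$
A_k\otimes_{k,\varphi}k^{tC_p}\to(A_k^{\otimes_kp})^{tC_p}
$$
of the underlying bounded complex. By exactness we may replace this complex by a vector space. The $p$-th tensor power of a vector space is the sum of an induced representation and of the lines spanned by $e^{\otimes p}$, for $e$ in a basis. So the map is an equivalence.
\end{proof}

Put $P=\pi_*\THH(A_k)^{h\Gamma}$. It is a graded module over the Noetherian ring
$$
\widehat R=R_k[[u]][\sigma,\beta]/(\sigma\beta-u),
$$
the graded completion of $R_k[\sigma,\beta]$.

\begin{lemma}\label{sigma}
The class $\sigma$ acts injectively on $P$, and $P/\sigma P=Q_k$. The module $P$ is finitely generated over $\widehat R$. If $\rho\in R_{\fo}$ and $\rho\beta^j$ kills $Q_{\fo}$, then $\rho\beta^j$ kills $P$.
\end{lemma}

\begin{proof}
Lift $\fo\to k$ to $\fo\to W=W(k)$. Let $\E$ be the $p$-completion of $\THH(W/\bS[z])$, where $z\mapsto p$. By \cite[Proposition 11.10]{BMS}, $\pi_*\E=W[\sigma]$. Setting $z=0$ gives $\E/p=\THH(k)$. Put
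$$
X_n=\THH(A_{\fo})\otimes_{\THH(\fo)}\tau_{<2n}\E,\qquad P_n=\pi_*X_n^{h\Gamma}.
$$
There are fibre sequences $N_W[2n]\to X_{n+1}\to X_n$, and $X_n/p=\THH(A_k)/\sigma^n$.

We compute $P_n$ rationally. The map of $E_\infty$-rings $\THH(\fo)_{\Q}=S^1\otimes\fo_{\Q}\to\E_{\Q}$ is a loop in the space of maps $\fo_{\Q}\to\E_{\Q}$. As $\fo_{\Q}$ is smooth, the fundamental group of this space is $\mathrm{Der}(\fo_{\Q},\pi_1\E_{\Q})=0$. So the map factors through $\fo_{\Q}$. It follows that
$$
(X_n)_{\Q}\simeq N_{\fo}\otimes_{\fo}\tau_{<2n}\E_{\Q}
$$
as modules over $\THH(\bS[\Z^r])$, hence compatibly with $\Gamma$ and $R_{\fo}$. Since $X_n$ is bounded and $Q_{\fo}$ is free, we obtain
\begin{equation}\label{rational}
P_n[1/p]\cong Q_W[1/p]\otimes_WW[\sigma]/\sigma^n,
\end{equation}
compatibly for all $n$.

The cokernel of $P_{n+1}\to P_n$ embeds in the free $W$-module $Q_W$, and is torsion by \eqref{rational}. So it is zero. By induction $P_n$ is a successive extension of copies of $Q_W$. In particular it has no $p$-torsion and embeds in \eqref{rational}. Thus $\rho\beta^j$ kills $P_n$. Here $\beta$ may be taken to be any complex orientation of the even ring $\E$, since two orientations differ by a unit.

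Reducing modulo $p$ gives $\pi_*(\THH(A_k)/\sigma^n)^{h\Gamma}=P_n/p$, with surjective transition maps. By Lemma \ref{cartier}, $\THH(A_k)$ is $\sigma$-complete. Hence $P=\varprojlim P_n/p$. So $\rho\beta^j$ kills $P$, and $P\to Q_k$ is surjective. By the long exact sequence for $\sigma$, surjectivity means that $\sigma$ is injective with cokernel $Q_k$. Finite generation follows from completeness.
\end{proof}

\subsection{Comparison of lengths}

The kernels of the maps from $\pi_0\HH(R_k/k)^{hS^1}$ and $\pi_0\HH(R_k/k)^{hC_p}$ to $R_k$ are nilpotent, because $\HH(R_k/k)$ is bounded. The element $x_i^p$ lifts to $\pi_0\HH(k[x_i^{\pm1}]/k)^{hS^1}$, the only obstruction being $d(x_i^p)=0$. We get a ring homomorphism
$$
\psi:R_k\to\pi_0\HH(R_k/k)^{hS^1}
$$
which lifts the $p$-th power map. We regard $H_k$ as an $R_k[\beta,t]$-module through $\psi$. It is finitely generated, by the homotopy fixed point spectral sequence.

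Let $\fp\subset R_k$ be a prime. For a module over $R_k[\beta]$, $R_k[\beta,t]$, $\widehat R$ or $\widehat R[1/\sigma]$, let $\ell_{\fp}$ denote the length of its localization at the prime generated by $\fp$. We shall use the following standard fact twice.
\begin{itemize}
\item[$(*)$] Let $O$ be a Noetherian local ring, and $\mathfrak q$ a prime such that $O/\mathfrak q$ is a discrete valuation ring with uniformizer $\varpi$. If a finitely generated module $Z$ is killed by a power of $\mathfrak q$ and has no $\varpi$-torsion, then $Z_{\mathfrak q}$ and $Z/\varpi Z$ have the same length.
\end{itemize}

\begin{lemma}\label{length}
Let $\fp$ be a minimal prime of $\Supp V_k$. Then $\ell_{\fp}(H_k)=\ell_{\fp}(Q_k)$, where $Q_k$ has its natural $R_k[\beta]$-module structure.
\end{lemma}

\begin{proof}
By Lemma \ref{sigma}, the annihilator of $V_{\fo}$ kills $P[1/\beta]$. This ideal cuts out $\Supp V_k$ in $\Spec R_k$. So the localization of $P$ at $(\fp,\sigma)$ is killed by a power of $\fp$, and $(*)$ gives $\ell_{\fp}(P)=\ell_{\fp}(Q_k)$.

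To compare $P$ with $H_k$, we compute $Z=\pi_*(N_k^{tC_p})^{h\Gamma}$ in two ways. The ring $k^{tC_p}$ is free of rank two over $k^{tS^1}=k^{hS^1}[1/t]$, and also over $\THH(k)[1/\sigma]$ through $\varphi$. Moreover $N_k^{tC_p}=N_k^{tS^1}\otimes_{k^{tS^1}}k^{tC_p}$ \cite[Lemma IV.4.12]{NS}. The functor $(-)^{h\Gamma}$ commutes with inverting $t$ or $\sigma$ up to $\beta$-adic completion, as one checks modulo $\beta$. On finitely generated modules this completion is exact. So $Z$ is a sum of two copies of the graded $\beta$-adic completion of $H_k[1/t]$. By Lemma \ref{cartier}, it is also a sum of two copies of $P[1/\sigma]$, which is already complete.

These descriptions make $Z$ a finitely generated module over $R_k[[\beta/t]][t^{\pm1}]$ through $\psi$, and over $\widehat R[1/\sigma]=R_k[[u]][\sigma^{\pm1}]$ through $\varphi$. Its lengths at $\fp$ are $2\ell_{\fp}(H_k)$ and $2\ell_{\fp}(P)$ respectively. Now $\varphi(\sigma)$ is a unit, and $\varphi(\beta)$ is a complex orientation, hence a unit multiple of $\beta$. So the two rings can be identified over $R_k$ in such a way that the two actions differ only on the variables $x_i$.

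The Frobenius of a spherical group algebra factors through homotopy fixed points, where it lifts the $p$-th power map on loops \cite[Lemma IV.3.1]{NS}. Thus $\varphi(x_i)$ and $\psi(x_i)$ both come from lifts of $x_i^p$ to $\pi_0\HH(R_k/k)^{hC_p}$. Their differences generate a nilpotent ideal. Filter $Z$ by the powers of this ideal. The two actions agree on the graded pieces, so the two lengths are equal.
\end{proof}

We can now complete the proof of Proposition \ref{twisted}.

\begin{proof}[Proof of Proposition \ref{twisted}]
Let $\fp$ be a minimal prime of $\Supp V_k$, and let $m=\ell_{\fp}(Q_k)>0$ be the length of $(V_k)_{\fp}$. Localize $H_k$ at $R_k\setminus\fp$ and divide by the $t$-torsion; call the result $\bar H$. Let $H'\subset\bar H$ be the submodule of elements killed by a power of $\fp$. By Lemma \ref{length}, $\ell_{\fp}(H')=m$. By $(*)$,
\begin{equation}\label{m}
\ell_{\fp}(H'/tH')=m.
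\end{equation}
The quotient $\bar H/H'$ has no $t$-torsion, so $H'/tH'\subset\bar H/t\bar H$. Also $H_k/tH_k\subset Q_k$. Hence $H'/tH'$ is a subquotient of the localization of $Q_k$. In \eqref{m}, the ring $R_k$ acts on this subquotient through $p$-th powers.

(ii) Suppose that $V_{\C}$ is finite dimensional. Then so is $V_k$. Every $\fp$ is maximal with perfect residue field, so $Q_k$ has length $m$ at $\fp$ for the action through $p$-th powers as well. By \eqref{m}, the graded map $H_k\to Q_k$ becomes surjective after inverting $\beta$. So the spectral sequence with first page $Q_k[\beta^{-1},t]$ degenerates, for every $k$ of odd characteristic. If the one over $\C$ did not degenerate, neither would the one over $\fo$. As $Q_{\fo}$ is free and compatible with base change, the first nonzero differential over $\fo$ would remain nonzero at the closed points of a dense open subset of $\Spec\fo$. This is a contradiction.

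(i) The complex $N_k$ is a representation of the group $L\Gamma\rtimes S^1\simeq\Z\ltimes(\Gamma\times S^1)$. The generator of $\Z$ therefore induces an automorphism $F$ of $H_k$. It commutes with $t$, which is pulled back from the quotient $S^1$. It commutes with $\psi(R_k)$, whose elements act by $S^1$-equivariant $\HH(R_k/k)$-linear endomorphisms. On $H_k/tH_k\subset Q_k$ it is multiplication by $f$. It follows that $F$ preserves $H'$, and acts on $H'/tH'$ as an $R_k[\beta]$-linear operator with $F^p=\psi(f)$. If $f$ is not a $p$-th power in the residue field of $\fp$, then adjoining $F$ extends that field by degree $p$. By \eqref{m}, $p$ then divides $m$.

Suppose now that $f$ is not constant on a component of $\Supp V_{\C}$, along which $V_{\C}$ has length $m$. Enlarge $\fo$ so that the component is defined over it. Over a dense open subset of $\Spec\fo$, its reduction is an integral component of $\Supp V_k$, the length along it is still $m$, and $df$ is generically nonzero on it. Taking $p>m$ gives a contradiction.
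\end{proof}

\section{Vanishing theorem}

From now on $S$ is projective and $\sA$ is a family over $S$. In view of Lemma \ref{family}, Theorem A is contained in the following statement.

\begin{theorem}\label{main}
For every ample line bundle $L$ on $S$,
$$
\bH^i(S,\Omega^*(\sE)\otimes L)=0\quad(i>d),\qquad
\bH^i(S,\Omega^*(\sE)\otimes L^{-1})=0\quad(i<d).
$$
\end{theorem}

\subsection{General pullbacks}

Let $a:Y\to S$ be a morphism from a smooth equidimensional variety. It is \emph{non-characteristic} if, for every $y\in Y$, no nonzero covector of $\Lambda$ at $a(y)$ pulls back to zero at $y$. We write $M_Y$ for the derived pullback of $M$, and $\sE_Y$ for the ordinary pullback of the Higgs sheaf $\sE$.

\begin{lemma}\label{nonchar}
If $a$ is non-characteristic, then $\sE$ and $\sO_Y$ are Tor-independent over $\sO_S$, and $\sH^*(M_Y/t)=\sE_Y$. Moreover $\sE_Y$ is a coherent Cohen--Macaulay sheaf on $T^*Y$, of pure dimension $\dim Y$ if nonzero.
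\end{lemma}

\begin{proof}
The map of cones $Y\times_S\Lambda\to T^*Y$ is finite. By Theorem \ref{strict}(i), the Liouville form vanishes on its image. So $\dim(Y\times_S\Lambda)\leq\dim Y$. By Theorem \ref{strict}(ii), the sheaf $\sO_Y\boxtimes\sE$ on $Y\times T^*S$ is Cohen--Macaulay of dimension $\dim Y+d$. Hence the $d$ local equations of the graph of $a$ form a regular sequence on it. All assertions follow.
\end{proof}

We call $Y\to S$ \emph{good} if $Y$ is smooth and projective, the map is non-characteristic, and $\bH^*(Y,\DR(M_Y))$ is a free $\C[t]$-module.

\begin{proposition}\label{good}
Let $a:\sY\to S$ be smooth, and let $g:\sY\to T$ be a projective morphism to a smooth variety. Then the fibres of $g$ over a dense open subset of $T$ are good.
\end{proposition}

\begin{proof}
We may assume that $T$ is affine and $g$ is smooth. Consider the triples $(y,\eta,\zeta)$ with $y\in\sY$, $\eta\in\Lambda_{a(y)}$, $\zeta\in T^*_{g(y)}T$ and $a^*\eta=g^*\zeta$. The Liouville forms of $T^*S$ and $T^*T$ have the same pullback to this variety. So its image in $T^*T$ is conic and isotropic, and lies in the zero section after shrinking $T$. Since $a^*$ is injective on covectors, the fibres of $g$ are then non-characteristic.

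Apply Theorem \ref{strict} to the family over $T$ given by Lemma \ref{functorial}(ii). After shrinking $T$, its Higgs sheaf is supported on the zero section and is a vector bundle. By Theorem \ref{strict}(iii), $\sH^*(M_T)$ is then locally free over $\sO_T[t]$. The derived fibres of $M_T$ therefore have free cohomology over $\C[t]$. These fibres are the complexes $R\Gamma(Y,\DR(M_Y))$, for $Y$ a fibre of $g$.
\end{proof}

Choose $m$ such that $L^m$ is very ample. For a basis $h=(h_0,\dots,h_r)$ of $H^0(S,L^m)$, let
$$
S_h=\{(s,z):z\in L_s^{\oplus(r+1)},\ z_i^m=h_i(s)\text{ for all }i\}.
$$
This is a Galois cover of $S$. The map $S_h\to\bP^r$, $(s,z)\mapsto[z]$, is a $\mu_m$-torsor over the inverse image of $S\subset\bP^r$ under the $m$-th power map. So it is finite and unramified, and it pulls $\sO(1)$ back to $L$. For $\gamma\in GL_{r+1}$, a subset $I\subset\{0,\dots,r\}$ and an integer $\nu\geq1$, put
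$$
Y_{I,\nu}=\{((s,z),y)\in S_h\times\bP^r:\ \gamma[z]=[y_0^\nu:\dots:y_r^\nu],\ y_i=0\text{ for }i\in I\}.
$$
As $(h,\gamma)$ varies, these schemes form a projective family whose total space is smooth over $S$. Indeed, the equations for $h$ are independent affine linear conditions, and $GL_{r+1}$ acts transitively on $\bP^r$. By Proposition \ref{good}, for very general $(h,\gamma)$ every $Y_{I,\nu}$ is good of dimension $d-|I|$, or empty if $|I|>d$. Fix such a pair.

Write $Y_I=Y_{I,1}$. Then $Y_\emptyset=S_h$, and the $Y_I$ are the closed strata of a simple normal crossing divisor on it. We continue to write $L$ for its pullbacks.

\subsection{Logarithmic Higgs complexes}

Fix $I$, and put $Y=Y_I$ and $e=\dim Y$. Assume $e\geq1$. Let $D_1,\dots,D_w\in|L|$ be the divisors $Y_{I\cup\{i\}}$, for $i\notin I$, and put $D=\sum D_i$. Note that $w\geq2$.

The kernel of $T^*Y\to T^*Y(\log D)$ at a point is the conormal space of the stratum through that point. All strata are non-characteristic, so this map is finite on the support of $\sE_Y$. Thus $\sE_Y$ is a coherent sheaf on $T^*Y(\log D)$, with support of dimension at most $e$. In particular the logarithmic Higgs complex
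$$
\Omega^*_{\log}(\sE_Y)=(\Omega^\bullet_Y(\log D)\otimes\sE_Y,\theta)
$$
has coherent cohomology sheaves. The next proposition takes the place of the decomposition theorem.

\begin{proposition}\label{three}
Let $1\leq j\leq w-1$, and put $h^i=\dim\bH^i(Y,\Omega^*_{\log}(\sE_Y)\otimes L^{-j})$. If $h^i=0$ for $|i-e|\geq2$, then $h^{e-1}=h^{e+1}=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a free family.} Let $\lambda_1,\dots,\lambda_w$ be variables of degree $2$. Make $\C[\lambda]$ a $\C[t]$-algebra by $jt=\sum\lambda_i$. Let $\epsilon$ be a local generator of $L$, and write the section defining $D_i$ as $u_i\epsilon$. The formula
$$
\nabla\epsilon^{-j}=\sum_i\lambda_i\,d\log u_i\otimes\epsilon^{-j}
$$
defines a flat logarithmic $t$-connection on $L^{-j}[\lambda]$, independent of $\epsilon$. Tensor it with $M_Y$ and form
$$
K=R\Gamma\Bigl(Y,\ \bigoplus_a\Omega^a_Y(\log D)[a]\otimes L^{-j}\otimes M_Y\otimes_{\C[t]}\C[\lambda]\Bigr).
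$$
This dg $\C[\lambda]$-module is bounded below. Put $G=M_Y/t$. The Higgs field maps $\tau^{\leq q}G$ into $\Omega^1_Y\otimes\tau^{\leq q+2}G$. So the complex of sheaves defining $K/(\lambda)$ is filtered by the subcomplexes
$$
\bigoplus_a\Omega^a_Y(\log D)[a]\otimes L^{-j}\otimes\tau^{\leq q+2a}G.
$$
By Lemma \ref{nonchar}, the resulting spectral sequence is
\begin{equation}\label{ss}
E_2^{i,q}=\bH^i(Y,\Omega^*_{\log,q}(\sE_Y)\otimes L^{-j})\Longrightarrow H^{i+q}(K/(\lambda)).
\end{equation}
Hence $\kappa=\dim H^*(K/(\lambda))$ is finite. It follows that $K$ is quasi-isomorphic to a free graded $\C[\lambda]$-module of rank $\kappa$, with a differential $\delta'$ that vanishes at $\lambda=0$.

Let $\alpha\in\Q^w$ satisfy $0<\alpha_i<1$ and $\sum\alpha_i=j$, and let $\nu$ be a common denominator. Consider the flat abelian cover $\pi:Y_{I,\nu}\to Y$. The eigensheaf of $\pi_*\Omega^\bullet_{Y_{I,\nu}}$ containing $\prod u_i^{\alpha_i}$ is $\Omega^\bullet_Y(\log D)\otimes L^{-j}$, with connection $\sum\alpha_i\,d\log u_i$ (cf. \cite[\S3]{EV}). By the projection formula, the restriction of $K$ to the line $\lambda=t\alpha$ is a direct summand of $R\Gamma(Y_{I,\nu},\DR(M_{Y_{I,\nu}}))$. Since $Y_{I,\nu}$ is good, the cohomology of this restriction is free over $\C[t]$. Its rank must then be $\kappa$, so $\delta'$ vanishes on the line. These lines are Zariski dense in $\C^w$. Hence $\delta'=0$.

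\emph{Step 2: a lower bound for $\kappa$.} Each differential of \eqref{ss} raises $i$ by at least two. By hypothesis, no nonzero differential enters or leaves the column $i=e$. Thus $\kappa\geq h^e$.

\emph{Step 3: an upper bound for $\kappa$.} Let $\Pi\subset\C^w$ be the hyperplane $\sum\lambda_i=0$, on which $t=0$. Each $\lambda\in\Pi$ gives a global logarithmic form $\eta_\lambda=\sum\lambda_i\,d\log u_i$. These forms generate $\Omega^1_Y(\log D)$, because $Y\to\bP^{w-1}$ is unramified and transverse to the coordinate strata. So the map
$$
Y\times\Pi\to T^*Y(\log D),\qquad(y,\lambda)\mapsto-\eta_\lambda(y),
$$
is smooth. Let $\sF$ be the pullback of $\sE_Y$ along it, tensored with $\omega_Y(D)\otimes L^{-j}$. Its support has dimension at most $\dim\Pi$, so it is finite over a dense open subset of $\Pi$. Hence the perfect complex $R\mathrm{pr}_{\Pi*}\sF[-e]$ is generically a vector bundle in degree $e$. By the Koszul resolution of the graph of $-\eta_\lambda$, its derived fibre at $\lambda$ is
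\begin{equation}\label{twistedhiggs}
R\Gamma\bigl(Y,(\Omega^\bullet_Y(\log D)\otimes\sE_Y\otimes L^{-j},\ \theta+\eta_\lambda)\bigr).
\end{equation}
The Euler characteristic of the fibres is constant. So for general $\lambda\in\Pi$, the total cohomology of \eqref{twistedhiggs} has dimension $h^e-h^{e-1}-h^{e+1}$.

Restrict $K$ to the line through such a $\lambda$, with coordinate $v$ of degree $2$. Construct \eqref{ss} with $G[v]$ in place of $G$. The rank over $\C[v]$ of its $E_2$-page is the dimension just computed. By Step 1, its abutment has rank $\kappa$. Together with Step 2, this gives
$$
h^e\leq\kappa\leq h^e-h^{e-1}-h^{e+1},
$$
and the proposition follows.
\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Write $C_I=\Omega^*(\sE_{Y_I})$. The complex $\Omega^*(\sE)$ is the Galois invariant part of the direct image of $C_\emptyset$ under $S_h\to S$. So it suffices to prove the following, for all $I$ and all $j\geq1$, with $e=\dim Y_I$:
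\begin{equation}\label{claim}
\bH^i(C_I\otimes L^j)=0\quad(i>e),\qquad\bH^i(C_I\otimes L^{-j})=0\quad(i<e).
\end{equation}
We use induction on $e$, the case $e=0$ being trivial. Let $e\geq1$, keep the notation $Y,D,w$ of the previous subsection, and put $C=C_I$. By Lemma \ref{nonchar}, $\sE_Y$ is Tor-independent of all strata of $D$. So the usual residue and restriction sequences stay exact after tensoring with it.

\emph{Step 1: large twists.} The complex $C$ has coherent cohomology in degrees $0,\dots,e$. So the first half of \eqref{claim} holds for $j\gg0$, by Serre vanishing. If $\iota:Y\to T^*Y$ is the zero section, then $C=\iota^!\sE_Y$. As $\sE_Y$ is Cohen--Macaulay of dimension $e$, its Grothendieck dual is a sheaf in degree $-e$. The dual of $C$ is the derived restriction of this object to the zero section, so it lies in degrees $\leq-e$. By Serre duality, the second half of \eqref{claim} also holds for $j\gg0$.

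\emph{Step 2: hyperplane sections.} Let $C'$ be the Higgs complex of $\sE_Y$ with logarithmic poles along $D_1$ only, and let $C''$ be the Higgs complex on $D_1$. There are exact sequences
$$
0\to C\to C'\to C''[-1]\to0,\qquad0\to C'\to C\otimes L\to C''\otimes L\to0.
$$
The induction hypothesis applies to $C''$. For $j\geq1$ it shows that
\begin{itemize}
\item[(a)] $\bH^i(C\otimes L^j)\to\bH^i(C\otimes L^{j+1})$ is surjective for $i>e$ and bijective for $i>e+1$;
\item[(b)] $\bH^i(C\otimes L^{-j-1})\to\bH^i(C\otimes L^{-j})$ is injective for $i<e$ and bijective for $i<e-1$.
\end{itemize}
With Step 1, this proves \eqref{claim} for $|i-e|\geq2$. It also reduces the remaining cases $i=e\pm1$ to $j=1$.

\emph{Step 3: the remaining degrees.} Put $C_{\log}=\Omega^*_{\log}(\sE_Y)$. The cone of $C\to C_{\log}$ is a successive extension of the complexes $C_{I\sqcup J}[-|J|]$ with $J\neq\emptyset$, by the weight filtration. The same holds for the fibre of $C_{\log}(-D)\to C$, by the resolution given by restriction to the strata. Let $1\leq j\leq w-1$. Since $\sO(D)=L^w$, the induction hypothesis yields
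\begin{equation}\label{compare}
\bH^i(C_{\log}\otimes L^{-j})\cong
\begin{cases}
\bH^i(C\otimes L^{-j}),&i<e,\\
\bH^i(C\otimes L^{w-j}),&i>e.
\end{cases}
\end{equation}
By Step 2 these groups vanish for $|i-e|\geq2$. By Proposition \ref{three} they vanish for $i=e\pm1$ too. Taking $j=1$ and $j=w-1$ in \eqref{compare}, we get $\bH^{e-1}(C\otimes L^{-1})=0$ and $\bH^{e+1}(C\otimes L)=0$. This completes the induction.
\end{proof}

\section{Applications}

Let $S$ be projective and let $\sA$ be a family over $S$ with $N\neq0$. As in the introduction, $\sK=\sH^{-n}(N)$ is its nonzero Hochschild homology sheaf of highest homological degree.

\begin{corollary}\label{kollar}
For every ample line bundle $L$ one has $H^i(S,\sK\otimes L)=0$ for $i>0$. If $L$ is also globally generated, then $\sK\otimes L^{d+1}$ is globally generated.
\end{corollary}

\begin{proof}
The kernel of the augmentation $M^r/t\to N$ has cohomology only in degrees $\geq-n+2$. So $\sE^q=0$ for $q<d-n$, and $\omega_S\otimes\sE^{d-n}=\sK$. Therefore $\Omega^*_{-n-d}(\sE)=\sK[-d]$, and Theorem \ref{main} gives the vanishing. It shows that $\sK\otimes L^{d+1}$ is $0$-regular with respect to $L$, which gives the second assertion.
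\end{proof}

The next statement extends Fujita's theorem \cite{Fu} on $f_*\omega_{X/S}$.

\begin{corollary}\label{fujita}
If $S$ is a curve, every locally free quotient of $\sK\otimes\omega_S^{-1}$ has nonnegative degree.
\end{corollary}

\begin{proof}
Otherwise there is a semistable quotient of negative degree. Its dual $\sF$ is semistable of positive degree, hence ample. Let $a:\bP(\sF)\to S$ be the projective bundle, with $a_*\sO(1)=\sF$. By semistability $\omega_{\bP(\sF)/S}^{-1}$ is nef, so $L=\sO(1)\otimes\omega_{\bP(\sF)/S}^{-1}$ is ample. By Lemma \ref{functorial}(i), $a^*\sA$ is a family whose top Hochschild homology sheaf is $a^*\sK\otimes\omega_{\bP(\sF)/S}$. Corollary \ref{kollar} gives
$$
H^1(S,\sK\otimes\sF)=H^1(\bP(\sF),a^*\sK\otimes\sO(1))=0.
$$
But $\sK\otimes\sF$ surjects onto $\omega_S$, and $H^1(S,\omega_S)\neq0$.
\end{proof}

\begin{corollary}\label{gv}
Let $S$ be an abelian variety. For all $q$ and $i$, the locus of $P\in\mathrm{Pic}^0(S)$ with $H^i(S,\sE^q\otimes P)\neq0$ has codimension at least $i$. In particular $\chi(S,\sE^q)\geq0$. The same holds for $\sK\cong\sE^{d-n}$.
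\end{corollary}

\begin{proof}
We follow Popa--Schnell \cite{PS}. First, $H^i(S,\sE^q\otimes L)=0$ for $L$ ample and $i>0$. To see this, use induction on $q$. As $\Omega^1_S$ is trivial, the last term of $\Omega^*_{q-2d}(\sE)$ is $\sE^q$, and the other terms are sums of sheaves $\sE^{q'}$ with $q'<q$. Hence, for $i>0$,
$$
H^i(S,\sE^q\otimes L)\cong\bH^{d+i}(S,\Omega^*_{q-2d}(\sE)\otimes L)=0.
$$
If $a:S'\to S$ is an isogeny, then $a^*\sE$ is the Higgs sheaf of the family $a^*\sA$. So $H^i(S',a^*\sE^q\otimes L')=0$ for all $i>0$, all isogenies $a$, and all ample $L'$ on $S'$. By Hacon's criterion \cite{Ha} (see also \cite{PS}), a coherent sheaf with this property satisfies the stated bound on codimensions. For general $P$ we get $\chi(S,\sE^q)=h^0(S,\sE^q\otimes P)\geq0$.
\end{proof}

\section{Appendix}

We construct the model used in \S\ref{setup}. The algebra $A$ is in general neither proper over $\C$ nor smooth over $R$, so To\"en's theorem \cite{To} on smooth and proper algebras does not apply directly.

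\begin{proposition}\label{spread}
Let $R=\C[\Z^r]$, and let $A$ be an $R$-algebra which is perfect over $R$ and smooth over $\C$. There exist a subring $\fo\subset\C$, smooth over $\Z$, and an algebra $A_{\fo}$ over $R_{\fo}=\fo[\Z^r]$, perfect over $R_{\fo}$ and smooth over $\fo$, such that $A_{\fo}\otimes_{\fo}\C\simeq A$ as $R$-algebras.
\end{proposition}

We use the following facts about associative algebras over a commutative ring \cite[\S2]{TVa}, \cite{To}.
\begin{itemize}
\item[(1)] The functor $\Perf$ commutes with filtered colimits of algebras.
\item[(2)] If $A$ is smooth, an $A^{op}\otimes A'$-module which is perfect over $A'$ is perfect.
\item[(3)] A compact algebra is smooth. Over a filtered colimit of base rings, it descends to a compact algebra at a finite stage.
\item[(4)] The space of maps $A\to A'$ is the fibre over $A'$ of the forgetful map from the space of $A'$-perfect $A^{op}\otimes A'$-modules to the space of perfect $A'$-modules.
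\end{itemize}

\begin{proof}
\emph{Step 1: $A$ is a compact $\C$-algebra.} Let $A'=\varinjlim A'_i$ be a filtered colimit. By (1), (2) and (4), it suffices to show that if a perfect $A^{op}\otimes A'_i$-module $J$ becomes perfect over $A'$, then it becomes perfect over $A'_l$ for some $l$. As $A$ is perfect over $R$, the module $J$ is perfect over $R\otimes A'_i$. The algebra $R$ is compact, being the algebra of chains on the loop space of the finite complex $\T=B\Z^r$. So the perfect $A'$-module $J\otimes_{A_i'}A'$, together with its $R$-action, descends to an $R\otimes A'_l$-module $J'$ which is perfect over $A'_l$. By (2), $J'$ is perfect over $R\otimes A'_l$. By (1), $J$ and $J'$ become isomorphic at a finite stage, as required.

By (3), the underlying $\C$-algebra of $A$ descends to a compact algebra $A_{\fo}$ over a finitely generated subring $\fo\subset\C$. We enlarge $\fo$ freely in what follows.

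\emph{Step 2: $A_{\fo}$ is bounded.} For an $\fo$-algebra $\fo'$, let $X(\fo')$ be the universal cover of the space of $\fo'$-linear categories, based at $\Perf(A_{\fo'})$. Its homotopy groups are
$$
\pi_2=\HH^0(A_{\fo'}/\fo')^\times,\qquad\pi_i=\HH^{2-i}(A_{\fo'}/\fo')\quad(i>2).
$$
By smoothness, Hochschild cochains commute with base change. So $X$ commutes with filtered colimits. The $R$-linear structure of $\Perf(A)$ is a pointed map $B\T\to X(\C)$. Its restriction along $\Sigma\T\to B\T$ descends to $X(\fo)$, because $\Sigma\T$ is a finite complex. This restriction gives an action of the group $\Z^r$ on the identity functor of $\Perf(A_{\fo})$. It thus makes the free module $A_{\fo}$ into a module $J$ over $R_{\fo}\otimes_{\fo}A_{\fo}$, which is perfect by (2).

On the other hand, the perfect $R$-module $A$ descends to $R_{\fo}$. Its $A$-action descends as well, since $A_{\fo}$ is compact. This gives a second module $J'$ over $R_{\fo}\otimes_{\fo}A_{\fo}$. It is perfect over $R_{\fo}$, and hence perfect by (2). The modules $J$ and $J'$ agree over $\C$. By (1) we may assume $J\simeq J'$. So $A_{\fo}$ is perfect over $R_{\fo}$, and in particular has finite Tor-amplitude over $\fo$.

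\emph{Step 3: the linear structure descends.} The Hochschild cochain complex of $A_{\fo}$ lies in the thick subcategory generated by $A_{\fo}$. So it has finite Tor-amplitude. Therefore the spaces $X(\fo')$ are $n$-truncated, with $n$ independent of $\fo'$. Maps from $B\T=(\C\bP^\infty)^r$ into them are then the same as maps from a fixed finite skeleton. Hence $B\T\to X(\C)$ descends to $X(\fo)$, and we may assume that it extends the map chosen in Step 2. This makes $\Perf(A_{\fo})$ an $R_{\fo}$-linear category. The endomorphism algebra $A_{\fo}$ of its generator becomes an $R_{\fo}$-algebra with underlying module $J$. Finally, a localization makes $\fo$ smooth over $\Z$.
\end{proof}

\end{document}
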